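\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ob}{\overline{\Omega}}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}

\begin{center}{\bf\Large Global Schauder estimates for nonuniformly elliptic equations in the optimal range of exponents}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

{\small\noindent{\bf Abstract}. We prove that the Dirichlet problem for a divergence form equation with $(p,q)$-growth and $\alpha$-H\"older coefficients has a solution whose gradient is H\"older continuous up to the boundary, provided $q<p+\alpha\max\{1,\frac{p-1}{n-1}\}$. For no choice of $n,p,\alpha$ can the right-hand side be increased. The same method gives interior regularity of bounded local minimizers in this range, which for every $p\ne n$ is strictly larger than the range $q/p<1+\alpha/n$ of De Filippis and Mingione.}

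\section{Introduction}

This paper is concerned with the Dirichlet problem
\begin{equation}\label{dir}
\dv\,A(x,Du)=0\quad\mbox{in }\Omega,\qquad u=g\quad\mbox{on }\partial\Omega,
\end{equation}
in a bounded domain $\Omega\subset\rn$, $n\ge2$, when the ellipticity ratio of $A$ is allowed to blow up with the gradient. Fix $1<p\le q$, $\alpha\in(0,1]$, $\mu\in[0,1]$ and $0<\lambda\le\Lambda$. The field $A:\ob\times\rn\to\rn$ is continuous, of class $C^1$ in $z$ where $\mu+|z|>0$, and satisfies
$$
\begin{array}{ll}
(H1)&\partial_zA(x,z)\xi\cdot\xi\ge\lambda(\mu+|z|)^{p-2}|\xi|^2,\\[2pt]
&|\partial_zA(x,z)|\le\Lambda(\mu+|z|)^{p-2}+\Lambda(\mu+|z|)^{q-2},\\[5pt]
(H2)&|A(x,0)|\le\Lambda,\qquad |A(x,z)-A(y,z)|\le\Lambda|x-y|^\alpha(1+|z|)^{q-1}.
\end{array}
$$
The matrix $\partial_zA$ need not be symmetric. Since $A(x,0)$ need not vanish, a right-hand side which is the divergence of a $C^\alpha$ field is included. If $A=\partial_zF$ we speak of the {\it variational case}, and normalize $F(x,0)=0$. A typical example is $F=(1+|z|^2)^{p/2}+\sum_ia_i(x)|z_i|^q$, with $q\ge2$ and $0\le a_i\in C^\alpha$.

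For $p=q$ the equation is uniformly elliptic, and the Schauder theory of \eqref{dir} is classical. By the theorems of Giaquinta--Giusti \cite{GG} and Lieberman \cite{L1}, $Du$ is H\"older continuous in $\ob$ if
\smallskip

\noindent{\it (H3) $\partial\Omega$ is of class $C^{1,\alpha}$ and $g\in C^{1,\alpha}(\ob)$.}
\smallskip

For $p<q$, gradient bounds were traditionally obtained by differentiating the equation, as in \cite{M}, which $(H2)$ does not allow. Interior Schauder estimates were a long-standing problem until the work of De Filippis and Mingione \cite{DM1}. In \cite{DM2} they proved that (relaxed) minimizers have locally H\"older continuous gradient when
\begin{equation}\label{old}
q<p+\alpha\,\frac pn .
\end{equation}
This leaves two questions. The first is whether the estimates hold up to the boundary. The second is to find, for a given $p$, the true limit on $q$, since the known counterexamples \cite{ELM}, \cite{BDS} come close to \eqref{old} only for $p$ close to $n$. We answer both. Our condition is
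\begin{equation}\label{gap}
q<p+\alpha\max\left\{1,\frac{p-1}{n-1}\right\}.
\end{equation}

\begin{thm}\label{glob}
Assume $(H1)$--$(H3)$ and \eqref{gap}.

1) Problem \eqref{dir} has a unique weak solution $u\in g+W^{1,q}_0(\Omega)$. It belongs to $C^{1,\beta}(\ob)$, and
\begin{equation}\label{est}
\|u\|_{C^{1,\beta}(\ob)}\le C,
\end{equation}
where $\beta\in(0,1)$ and $C$ depend only on $n,p,q,\alpha,\lambda,\Lambda,\Omega$ and $\|g\|_{C^{1,\alpha}(\ob)}$.

2) In the variational case, $u$ is the unique minimizer of $\int_\Omega F(x,Dv)\,dx$ in $g+W^{1,1}_0(\Omega)$.
\end{thm}

\noindent{\it Remark.} The range \eqref{gap} strictly contains \eqref{old} unless $p=n$. If $q$ is larger than the right-hand side of \eqref{gap}, the examples of Balci, Diening and Surnachev \cite{BDS} show that \eqref{dir} may have no Lipschitz solution; see Section 2.
\medskip

As far as we know, no gradient bound up to the boundary was available for the class $(H1)$--$(H3)$, however small $q-p>0$ is. The classical barrier constructions \cite{Se} require the equation to be written in non-divergence form. The boundary Lipschitz estimates in \cite{BDMS}, \cite{DP}, and their parabolic counterpart \cite{Str}, cover systems, but in convex domains and with zero boundary data. For H\"older coefficients and general data, global higher integrability of the gradient was obtained in \cite{K}.

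Our starting point is an idea of Rend\'on, Sirakov and Soares \cite{RSS}. To estimate $u/\mathrm{dist}(\cdot,\partial\Omega)$ for a linear equation in divergence form, they follow Finn and Gilbarg \cite{FG} in using a solution of the frozen equation on a small region touching the boundary. They then control the error by Stampacchia's maximum principle, with no recourse to Green functions. Their argument also uses a global $C^1$-estimate, which in our situation is the thing to be proved. We do without it by repeating the comparison on dyadic boundary layers, as is often done for non-divergence equations (see \cite{Sa}).

Two observations make this work in the whole range \eqref{gap}. Call a set {\it $h$-thin} if it is disjoint from its translate by some vector of length $h$. First, on an $h$-thin set Stampacchia's method gains a factor $h|\log h|$, whatever the extent of the set, and it does so without using an upper bound for $\partial_zA$. Second, the interior problem has the same structure as the boundary one. If $|e|=1$ and $u(x+2he)-u(x)\le2Kh$ for all $x$, then
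$$
\{x\::\:u(x+he)-u(x)>Kh\}\quad\mbox{is $h$-thin}.
$$
Thus one comparison lemma shows that the slope of $u$ at the boundary, and then all its difference quotients, increase by a summable amount each time $h$ is halved. Comparison of a solution with its translates is an old device, see \cite{HaS}. Nonlinear functions of finite differences were used as test functions in \cite{BLS}, \cite{DM2}, within a Moser iteration in Besov spaces. We need no fractional spaces here.
\medskip

The gradient bound we prove is local, and this leads to our second result. Recall that $u\in W^{1,1}_{\rm loc}(\Omega)$ is a {\it local minimizer} if $F(\cdot,Du)\in L^1_{\rm loc}(\Omega)$ and $\int_EF(x,Du)\le\int_EF(x,Dv)$ whenever $v\in W^{1,1}_{\rm loc}(\Omega)$ coincides with $u$ outside a compact set $E\subset\Omega$.

\begin{thm}\label{loc}
Assume $A=\partial_zF$ satisfies $(H1)$--$(H2)$, and \eqref{gap} holds. Let $u$ be a local minimizer; if $p\le n$, assume $u$ is locally bounded. Then $Du$ is locally H\"older continuous in $\Omega$. For each ball $B_{5R}\Subset\Omega$, the norm $\|Du\|_{L^\infty(B_R)}$ is bounded in terms of $n,p,q,\alpha,\lambda,\Lambda,R$ and $\|u\|_{L^\infty(B_{5R})}$.
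\end{thm}

There is no relaxation of the functional in Theorem \ref{loc}, and no hypothesis on the Lavrentiev gap. Local boundedness follows from De Giorgi's iteration when $(n-p)q<np$, in particular under \eqref{old}; see \cite{HS} for references and finer results.

The condition $q\le p+\alpha$ for bounded minimizers was found by Colombo and Mingione \cite{CM} for the double phase integrand $|z|^p+a(x)|z|^q$. For such integrands it was also shown in \cite{BCM} that $C^{0,\gamma}$ minimizers are regular if $(q-p)(1-\gamma)<\alpha$, a condition we shall meet below. These integrands, like those in \cite{HO}, are uniformly elliptic for each fixed $x$, which is not true of $(H1)$. For $p>n$ the range \eqref{gap} appears to be new even in the double phase case.

Section 2 discusses optimality and what remains open. All proofs of the two theorems are in Section 3.

\section{Further comments}

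Let us see why \eqref{gap} cannot be improved. Suppose $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$ and let $Q=(-1,1)^n$. The construction of \cite{BDS} for the double phase integrand gives a compact null set $\Sigma\subset Q$, a weight $0\le a\in C^\alpha(\overline Q)$, a function $w\in W^{1,p}(Q)$ and a divergence free field $b\in L^1(Q)$, with the following properties. Both $w$ and $b$ are smooth in $\overline Q\setminus\Sigma$; $Dw=0$ a.e.\ in $\{a>0\}$; $b=0$ a.e.\ in $\{a=0\}$; and
$$
\int_{\{a>0\}}a^{-\frac1{q-1}}|b|^{\frac q{q-1}}<\infty,\qquad\int_{\partial Q}w\,b\cdot\nu=1 .
$$
Take a smooth domain with $\Sigma\subset\Omega\Subset Q$. The last identity also holds on $\partial\Omega$, because $\dv(wb)=0$ off $\Sigma$. Let $F=|z|^p+a(x)|z|^q$. If $v$ is Lipschitz and equals $tw$ on $\partial\Omega$, $t>0$, then
$$
t=\int_\Omega b\cdot Dv\le C\Big(\int_\Omega a|Dv|^q\Big)^{1/q}.
$$
So the energy of $v$ is at least $ct^q$, while that of $tw$ is $Ct^p$. For large $t$ no Lipschitz function is a minimizer in $W^{1,1}$ with these smooth boundary values. A Lipschitz solution of \eqref{dir} would be such a minimizer, by \eqref{conv} below, so there is none.

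In the opposite direction, Theorem \ref{glob} excludes the Lavrentiev phenomenon under \eqref{gap} and $(H3)$: the infima of the energy over Lipschitz and over $W^{1,1}$ functions agree. For double phase integrands this was known when $q\le p+\alpha\max\{1,p/n\}$, see \cite{ELM}, \cite{BGS}. We pass from $p/n$ to $(p-1)/(n-1)$ by showing that for $p>n$ solutions are more regular than Morrey's embedding predicts, for any $q$ (Lemma \ref{hold}). The proof estimates the energy between two nearby levels, as in the theory of measure data problems \cite{BG}. The resulting limit exponent $(p-n)/(p-1)$ is the one recently obtained by Baroni \cite{Ba} for equations of $p$-Laplace type with measure data.

We do not decide the case of equality in \eqref{gap}, since the logarithm in Lemma \ref{comp} has to be absorbed by a positive power of $h$. Nor do we look for the best $\beta$ in \eqref{est}: once the gradient is bounded, this is a question about uniformly elliptic equations. Finally, our proofs rely on truncations and do not apply to systems.

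\section{Proofs}

\subsection{Preliminaries}

We first state the uniformly elliptic result we use.

\begin{thm}\label{lieb} (Lieberman, \cite[Theorem 1]{L1}, \cite[Theorem 1.7]{L2})
Assume $(H1)$--$(H2)$ with $p=q$. Bounded weak solutions of $\dv\,A(x,Du)=0$ have locally H\"older continuous gradient. If $(H3)$ holds and $u\in g+W_0^{1,p}(\Omega)$ is such a solution, then $u\in C^{1,\beta}(\ob)$, with $\beta>0$ and the norm controlled by $n,p,\alpha,\lambda,\Lambda,\Omega$, $\|g\|_{C^{1,\alpha}(\ob)}$ and $\|u\|_{L^\infty(\Omega)}$.
\end{thm}

\noindent{\it Remark 3.1.} Theorem \ref{lieb} also applies for $q>p$ to solutions with $|Du|\le M$, $M\ge1$, the constants then depending on $q$ and $M$. Indeed, replace $A$ by
$$
\chi(z)A(x,z)+N\omega(|z|)|z|^{p-2}z .
$$
Here $0\le\chi\le1$ is smooth, equal to $1$ for $|z|\le2M$ and to $0$ for $|z|\ge3M$, and $\omega$ is smooth and nondecreasing, equal to $0$ on $[0,M]$ and to $1$ on $[2M,\infty)$. The second term is monotone, and for large $N$ its derivative absorbs $A\otimes D\chi$. Hence the new field satisfies $(H1)$--$(H2)$ with $q=p$, and it equals $A$ for $|z|\le M$.
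\medskip

The a priori estimates use only the following consequences of $(H1)$--$(H2)$. Set $m=\max\{p,2\}$. There is $L=L(n,p,q,\lambda,\Lambda)$ such that for all $M\ge1$, $|z|,|w|\le M$ and $x,y\in\ob$,
\begin{align}
&(A(x,z)-A(x,w))\cdot(z-w)\ge L^{-1}M^{p-m}|z-w|^m,\label{s1}\\
&|A(x,z)|\le LM^{q-1},\qquad|A(x,z)-A(y,z)|\le LM^{q-1}|x-y|^\alpha,\label{s2}\\
&|A(x,z)-A(x,w)|\le LM^{q-1}|z-w|/|z|\qquad\mbox{if }|z|\ge4.\label{s3}
\end{align}
Inequality \eqref{s1} holds since its left side is at least $c(\mu+|z|+|w|)^{p-2}|z-w|^2$. Inequality \eqref{s3} follows from \eqref{s2} if $|z-w|\ge|z|/2$, and otherwise from the bound $|\partial_zA(x,\zeta)|\le C|\zeta|^{q-2}$ for $|\zeta|\ge2$.

From \eqref{s1} (with $M=2|z-w|$, when $|z-w|\ge1+N$), \eqref{s2} and Young's inequality we get
\begin{equation}\label{coer}
A(x,z)\cdot(z-w)\ge c|z-w|^p-C(N)\qquad\mbox{for }z\in\rn,\ |w|\le N .
\end{equation}
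In the variational case $F$ is strictly convex in $z$, and
\begin{equation}\label{Fgr}
c|z|^p-C\le F(x,z)\le C(1+|z|^q).
\end{equation}

If $u\in g+W^{1,q}_0(\Omega)$ solves \eqref{dir} and $k\ge\sup_\Omega|g|$, testing with $(u-k)^+$ and using \eqref{coer} gives $\int_{\{u>k\}}|Du|^p\le C|\{u>k\}|$. The same holds for $-u$. By Stampacchia's argument \cite{St},
\begin{equation}\label{linf}
\|u\|_{L^\infty(\Omega)}\le\|g\|_{L^\infty(\Omega)}+C(n,p,q,L,|\Omega|).
\end{equation}

We end with two facts on thin sets. The second is the way we freeze coefficients.

\begin{lem}\label{thin}
Let $O\subset\rn$ be open and $h$-thin, and let $\varphi$ be a Lipschitz function with compact support in $O$. Then
\begin{equation}\label{poin}
\int|\varphi|\le h\int|D\varphi|,
\end{equation}
and for every vector field $X\in C^\alpha(O)$,
\begin{equation}\label{freeze}
\Big|\int X\cdot D\varphi\Big|\le C(n)\,[X]_{C^\alpha(O)}\,h^\alpha\int|D\varphi| .
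\end{equation}
\end{lem}

\noindent{\it Proof.} Let $O\cap(O+b)=\emptyset$, $|b|=h$. Then $\varphi(x+b)=0$ for $x\in O$, so $\int|\varphi|\le\int|\varphi(x)-\varphi(x+b)|\,dx\le h\int|D\varphi|$.

Next take a smooth partition of unity $\{\zeta_i\}$ of $\rn$ with supports of diameter at most $Ch$ and $\sum|D\zeta_i|\le C/h$. Pick $x_i\in O\cap\mathrm{supp}\,\zeta_i$ whenever this set is nonempty. Since $\int D(\zeta_i\varphi)=0$,
$$
\Big|\int X\cdot D\varphi\Big|=\Big|\sum_i\int(X-X(x_i))\cdot D(\zeta_i\varphi)\Big|\le C[X]_{C^\alpha(O)}h^\alpha\int\Big(|D\varphi|+\frac{|\varphi|}h\Big),
$$
and we use \eqref{poin}.\qed

\subsection{Proof of Theorem \ref{glob}}

The main tool is a comparison principle for approximate solutions on thin sets.

\begin{lem}\label{comp}
Assume \eqref{s1}--\eqref{s2}. Let $\eps\in(0,1/4)$, $C_0,M\ge1$ and $h,s\in(0,1]$, with
\begin{equation}\label{small}
M^{q-p}h^{\alpha-3\eps}\le1 .
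\end{equation}
Let $O\subset\Omega\cap B_s$ be open and $h$-thin. Let $v_1,v_2$ be Lipschitz on $\overline O$ with constant $C_0M$, and suppose that
$$
v_1\le v_2+C_0Mh\quad\mbox{in }O,\qquad v_1\le v_2\quad\mbox{on }\partial O\cap B_s,
$$
\begin{equation}\label{appr}
\int\big(A(x,Dv_1)-A(x,Dv_2)\big)\cdot D\varphi\le C_0M^{q-1}h^\alpha\int|D\varphi|
\end{equation}
for all Lipschitz $\varphi\ge0$ with compact support in $O$. Then, with $\sigma=\eps/(2m)$ and $C_1=C_1(n,p,q,L,\eps,C_0)$,
$$
v_1\le v_2+C_1Mh^{1+\sigma}\qquad\mbox{in }\;O\cap B_{s-h^{2\eps}}.
$$
\end{lem}

\noindent{\it Proof.} Let the balls be centered at the origin. Set
$$
\psi(x)=C_0Mh^{1-2\eps}\big(|x|-s+h^{2\eps}\big)^+,\qquad W=(v_1-v_2-\psi)^+ .
$$
Since $\psi=C_0Mh$ on $\partial B_s$, we have $W=0$ on the whole of $\partial O$. Extended by zero, $W$ is Lipschitz in $\rn$ with constant $3C_0M$. As $\psi=0$ in $B_{s-h^{2\eps}}$, it is enough to estimate $S=\max W$.

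For $k>0$ let $E_k=\{W>k\}$. The function $\varphi=(W-k)^+$ is admissible in \eqref{appr}, and $Dv_1-Dv_2=D\varphi+D\psi$ a.e.\ in $E_k$. By \eqref{appr}, \eqref{s2} and \eqref{small},
\begin{align*}
\int_{E_k}\big(A(x,Dv_1)-A(x,Dv_2)\big)\cdot(Dv_1-Dv_2)&\le CM^q(h^\alpha+h^{1-2\eps})|E_k|\\
&\le CM^ph^\eps|E_k| .
\end{align*}
Hence $\int_{E_k}|Dv_1-Dv_2|^m\le CM^mh^\eps|E_k|$, by \eqref{s1}. H\"older's inequality and $|D\psi|\le C_0Mh^{2\sigma}$ give
$$
\int_{E_k}|DW|\le CMh^{2\sigma}|E_k| .
$$
Put $Y(k)=\int(W-k)^+$. This is a Lipschitz function with $Y'(k)=-|E_k|$ a.e. By \eqref{poin},
$$
Y(k)\le-\ell\,Y'(k),\qquad\mbox{where }\;\ell=CMh^{1+2\sigma}.
$$
Therefore $Y(S/2)\le Y(0)e^{-S/(2\ell)}\le|B_1|Se^{-S/(2\ell)}$. On the other hand, $W\ge3S/4$ in a ball of radius $S/(12C_0M)$, so $Y(S/2)\ge cS(S/M)^n$.

If $S\le Mh^2$ we are done. Otherwise these two bounds give $h^{2n}\le Ce^{-S/(2\ell)}$, that is,
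$$
S\le2\ell\log(Ch^{-2n})\le C_1Mh^{1+\sigma}.\eqno\square
$$

We now prove the a priori gradient bound. We extend $g$ to a function in $C^{1,\alpha}(\rn)$ and write $G=\sup|Dg|$.

\begin{prop}\label{grad}
Assume \eqref{s1}--\eqref{s3} and $(H3)$, and let $\gamma\in[0,1)$ satisfy
\begin{equation}\label{gam}
(q-p)(1-\gamma)<\alpha .
\end{equation}
Let $u\in C^1(\ob)$ be a weak solution of $\dv\,A(x,Du)=0$ in $\Omega$. Let $B_{2R}$ be a ball such that $u=g$ on $\partial\Omega\cap B_{2R}$ and
$$
|u(x)-u(y)|\le H|x-y|^\gamma\qquad\mbox{for }x,y\in\Omega\cap B_{2R}.
$$
Then $|Du|\le C$ in $\Omega\cap B_R$, where $C$ depends on $n,p,q,\alpha,L,\gamma,H,R,\Omega$ and $\|g\|_{C^{1,\alpha}}$. If $B_{2R}\subset\Omega$, then \eqref{s3} is not needed and $C$ is independent of $\Omega$ and $g$.
\end{prop}

\noindent{\it Proof.} If $B_{2R}\subset\Omega$ the function $g$ plays no role, and we take $G=0$. By \eqref{gam} we can fix $\kappa$, and then $\eps\in(0,1/4)$, such that
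$$
\max\Big\{\frac34,\frac{q-p}\alpha\Big\}<\kappa<\frac1{1-\gamma},\qquad q-p\le\kappa(\alpha-3\eps).
$$

{\it Step 1. Choice of a point and of the scales.} Let $d_B(x)=\mathrm{dist}(x,\rn\setminus B_{2R})$. Let $x_0$ maximize $d_B|Du|^\eps$ over $\ob$, and set $M=|Du(x_0)|$. If $d_B(x_0)M^\eps\le2$, then $|Du|\le(2/R)^{1/\eps}$ in $\Omega\cap B_R$. So assume
$$
r:=M^{-\eps}<d_B(x_0)/2 .
$$
We have $d_B\ge d_B(x_0)/2$ both in $B_R$ and in $B_r(x_0)$, hence $|Du|\le2^{1/\eps}M$ in the parts of $\Omega$ lying in these balls. It remains to show that a large $M$ leads to a contradiction. Here ``large'' refers only to the quantities listed in the statement.

From now on $x_0=0$, and balls are centered at this point. We extend $u$ by $g$ to $B_r\setminus\Omega$. For $M\ge G$ the extension is Lipschitz in $B_r$ with constant $2^{1/\eps}M$, and
\begin{equation}\label{hol}
|u(x)-u(y)|\le H|x-y|^\gamma+G|x-y|,\qquad x,y\in B_r .
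\end{equation}
Set $h_j=2^{-j}M^{-\kappa}$, $j\ge0$. For $M\ge1$ each $h_j$ satisfies \eqref{small}. In all applications of Lemma \ref{comp} below, $C_0$, and hence $C_1$, can be taken independent of $M$ and $j$. Since $\kappa(1-\gamma)<1$ and $2\kappa>1$, for large $M$ we have
\begin{equation}\label{large}
Hh_0^{\gamma-1}+G\le\frac M{32},\qquad h_0\le\sum_{j\ge0}h_j^{2\eps}\le\frac r8,\qquad2C_1\sum_{j\ge0}h_j^\sigma\le\frac1{16}.
\end{equation}

{\it Step 2. The slope at the boundary.} This step is omitted if $B_r\subset\Omega$. Otherwise $B_r$ meets $\partial\Omega$. As $r$ is small, after a rotation
$$
\Omega\cap B_r=\{\rho>0\}\cap B_r,\qquad\rho(x)=x_n-f(x'),\qquad|Df|\le1,\quad[Df]_{C^\alpha}\le C .
$$
In particular $1\le|D\rho|\le2$. We claim that
\begin{equation}\label{bdry}
|u-g|\le\frac M8\,\rho\qquad\mbox{in }\;\{0\le\rho\le h_0\}\cap B_{r/2}.
\end{equation}
Define
$$
K_0=\frac M{16},\quad K_{j+1}=K_j+2C_1Mh_j^\sigma,\qquad s_0=\frac{3r}4,\quad s_{j+1}=s_j-h_j^{2\eps}.
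$$
By \eqref{large}, $K_j\le M/8$ and $s_j\ge r/2$. So \eqref{bdry} follows if we prove, for all $j$, that
\begin{equation}\label{ind1}
|u-g|\le K_j\rho\qquad\mbox{in }\;\{h_j\le\rho\le h_0\}\cap B_{s_j}.
\end{equation}
Note that if $x\in B_{s_0}$ and $0\le\rho(x)\le h_0$, then $x-\rho(x)e_n\in\partial\Omega\cap B_r$, and $u=g$ at this point. For $\rho(x)=h_0$ this gives $|u(x)-g(x)|\le Hh_0^\gamma+Gh_0$, and \eqref{ind1} holds for $j=0$.

Assume \eqref{ind1} for some $j$. The set $O=\{0<\rho<h_j\}\cap B_{s_j}$ is disjoint from $O+h_je_n$, so it is $h_j$-thin. Take $v_1=u$ and $v_2=g+K_j\rho$. Then $v_1\le v_2$ on $\partial O\cap B_{s_j}$, and $v_1-v_2\le CMh_j$ in $O$ by the Lipschitz bound. Moreover,
$$
4\le M/32\le|Dv_2|\le M,\qquad[Dv_2]_{C^\alpha}\le CM .
$$
By \eqref{s2} and \eqref{s3}, the field $X=A(\cdot,Dv_2)$ satisfies $[X]_{C^\alpha(O)}\le CM^{q-1}$. Thus \eqref{appr}, with $h=h_j$, follows from \eqref{freeze} and the equation for $u$. Lemma \ref{comp} yields
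$$
u-g\le K_j\rho+C_1Mh_j^{1+\sigma}\qquad\mbox{in }\;O\cap B_{s_{j+1}},
$$
and the right side is at most $K_{j+1}\rho$ where $\rho\ge h_j/2$. The choice $v_1=g-K_j\rho$, $v_2=u$ gives the same bound for $g-u$. This proves \eqref{ind1} for $j+1$, and hence \eqref{bdry}.
\smallskip

{\it Step 3. Difference quotients.} Let $e=Du(0)/M$, and define
$$
N_0=\frac M2,\quad N_{j+1}=N_j+C_1Mh_{j+1}^\sigma,\qquad t_0=\frac r4,\quad t_{j+1}=t_j-h_{j+1}^{2\eps}.
$$
By \eqref{large}, $N_j\le3M/4$ and $t_j\ge r/8$. We claim that for all $j$
\begin{equation}\label{ind2}
u(x+h_je)-u(x)\le N_jh_j\qquad\mbox{for }x\in B_{t_j}.
\end{equation}
For $j=0$ this follows from \eqref{hol} and \eqref{large}. Assume \eqref{ind2} for some $j$, write $h=h_{j+1}=h_j/2$, and set
$$
O=\{x\in B_{t_j}\::\:u(x+he)-u(x)>N_jh\}.
$$
If $x$ and $x+he$ were both in $O$, adding the two inequalities would contradict \eqref{ind2}. So $O$ is $h$-thin.

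Next, $O\subset\Omega$ and $O+he\subset\Omega$. Indeed, let $x\in B_{t_j}$ and suppose one of the points $x$, $x+he$ is not in $\Omega$. At that point $u=g$ and $\rho\le0$. At the other point $\rho\le2h\le h_0$, so $|u-g|\le Mh/4$ there, by \eqref{bdry}. Hence $u(x+he)-u(x)\le(M/4+G)h\le N_jh$, and $x\notin O$.

Take $v_1=u(\cdot+he)$ and $v_2=u+N_jh$. Then $v_1=v_2$ on $\partial O\cap B_{t_j}$, and $v_1-v_2\le2^{1/\eps}Mh$ in $O$. For Lipschitz $\varphi$ with compact support in $O$, the equation gives
$$
\int A(x+he,Dv_1)\cdot D\varphi=0=\int A(x,Dv_2)\cdot D\varphi ,
$$
so \eqref{appr} follows from \eqref{s2}. By Lemma \ref{comp},
$$
u(x+he)-u(x)\le N_jh+C_1Mh^{1+\sigma}=N_{j+1}h\qquad\mbox{in }\;O\cap B_{t_{j+1}}.
$$
In $B_{t_{j+1}}\setminus O$ this holds by the definition of $O$. So \eqref{ind2} is proved.

Letting $j\to\infty$ in \eqref{ind2}, we find $Du\cdot e\le3M/4$ in $\Omega\cap B_{r/8}$. Since $u\in C^1(\ob)$, this contradicts $Du(0)\cdot e=M$.\qed

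For $p\le n$ we shall use Proposition \ref{grad} with $\gamma=0$. For $p>n$ we need the following H\"older estimate, which involves no restriction on $q$. Its second part will serve for Theorem \ref{loc}.

\begin{lem}\label{hold}
Let $p>n$ and $0<\gamma<\frac{p-n}{p-1}$.

(a) Assume \eqref{s1}--\eqref{s2} and $(H3)$. If $u\in C^1(\ob)$ solves \eqref{dir}, then $\|u\|_{C^\gamma(\ob)}\le C(n,p,q,L,\gamma,\Omega,\|g\|_{C^1})$.

(b) Assume $A=\partial_zF$ satisfies $(H1)$--$(H2)$. If $u$ is a local minimizer in $B_{2R}$ and $|u|\le N$, then $\|u\|_{C^\gamma(B_R)}\le C(n,p,q,L,\gamma,R,N)$.
\end{lem}

\noindent{\it Proof.} In case (a) let $U=V=\Omega$, fix $x\in U$, and set
$$
\phi(y)=\min\{|y-x|,\mathrm{dist}(y,\partial\Omega)\}.
$$
In case (b) let $U=B_R$, $V=B_{2R}$, $g=0$, fix $x\in U$, and set $\phi(y)=|y-x|$. In both cases $u$ is continuous. For $\tau\in[0,1]$ and $t\in(0,1]$ put
$$
w=w_\tau=u-g-(u-g)(x)-\tau\phi,\qquad T(w)=\max\{-t,\min\{w,t\}\}.
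$$
We claim that
\begin{equation}\label{lev}
\int_U|DT(w_\tau)|^p\le C\big(|V\cap\{|w_\tau|<t\}|+t\big).
\end{equation}
In case (a) the Lipschitz function $T(w)$ is constant on $\partial\Omega$. Hence
$$
0=\int_\Omega A(y,Du)\cdot DT(w)=\int_{\{|w|<t\}}A(y,Du)\cdot(Du-Dg-\tau D\phi),
$$
and \eqref{lev} follows from \eqref{coer}.

In case (b) take $\eta\in C_c^\infty(V)$ with $0\le\eta\le1$ and $\eta=1$ in $U$. Let $\chi$ be the characteristic function of $\{|w|<t\}$, and
$$
v=u-\tfrac12\eta^q\big(T(w)+tw\big),\qquad\omega=\tfrac12\eta^q(\chi+t)\in[0,1].
$$
Where $\eta=0$ we have $Dv=Du$. Where $\eta>0$,
$$
Dv=(1-\omega)Du+\omega Z,\qquad Z=\tau D\phi-q\,\frac{T(w)+tw}{\chi+t}\,\frac{D\eta}\eta,\qquad|Z|\le\frac C\eta .
$$
By minimality, convexity and \eqref{Fgr},
$$
\int\omega F(y,Du)\le\int\omega F(y,Z)\le C\int_V(\chi+t).
$$
The lower bound in \eqref{Fgr} now gives \eqref{lev}.

Fix $\theta\in(0,1)$ with $\gamma\le(p-n)/(p-\theta)$. For each $y\in V\setminus\{x\}$, the set of $\tau\in[0,1]$ for which $|w_\tau(y)|<t$ has measure at most $\min\{1,2t/\phi(y)\}\le(2t/\phi(y))^\theta$. Also $\int_V\phi^{-\theta}\le C$, uniformly in $x$, because $\theta<1$. By Fubini's theorem, for each $t$ there is $\tau$ such that $|V\cap\{|w_\tau|<t\}|\le Ct^\theta$. Since $w_\tau(x)=0$, Morrey's inequality and \eqref{lev} give for this $\tau$
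\begin{equation}\label{mor}
|T(w_\tau(y))|\le C|y-x|^{1-n/p}\,t^{\theta/p},\qquad y\in U .
\end{equation}
Given $y\in U\setminus\{x\}$, choose $t=K|y-x|^{(p-n)/(p-\theta)}$, with a constant $K$ so large that the right side of \eqref{mor} is less than $t$. If $t\le1$ we infer $|w_\tau(y)|<t$, so $|u(y)-u(x)|\le t+C|y-x|$. If $t>1$ we use that $u$ is bounded, by \eqref{linf} or by hypothesis.\qed

\noindent{\it Proof of Theorem \ref{glob}.} If $p\le n$ let $\gamma=0$. If $p>n$, note that $1-\frac{p-n}{p-1}=\frac{n-1}{p-1}$, and take $\gamma<\frac{p-n}{p-1}$ close to this value. In both cases \eqref{gap} ensures \eqref{gam}.

For $\delta\in(0,1)$ let $\vartheta_\delta$ be a standard mollifier supported in $B_\delta$, and set
$$
A_\delta(x,z)=\int A(x,z-\zeta)\vartheta_\delta(\zeta)\,d\zeta+\delta(1+|z|^2)^{\frac{q-2}2}z .
$$
These fields satisfy \eqref{s1}--\eqref{s3} with a constant $L$ independent of $\delta$. For \eqref{s1}--\eqref{s2} we apply the same inequalities for $A$ with $2M$ in place of $M$, and note that the last term is monotone. For \eqref{s3} we use that $|\partial_zA_\delta|\le C|z|^{q-2}$ when $|z|\ge2$. Furthermore, $A_\delta$ satisfies $(H1)$--$(H2)$ with both exponents equal to $q$, with $\mu=1$, and with constants depending on $\delta$.

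By the Browder--Minty theorem there is a weak solution $u_\delta\in g+W^{1,q}_0(\Omega)$ of $\dv\,A_\delta(x,Du_\delta)=0$. It is bounded independently of $\delta$ by \eqref{linf}, and belongs to $C^1(\ob)$ by Theorem \ref{lieb}. If $p>n$, it is bounded in $C^\gamma(\ob)$ independently of $\delta$, by Lemma \ref{hold}(a). Proposition \ref{grad}, with a ball $B_R\supset\Omega$, gives
$$
\|Du_\delta\|_{L^\infty(\Omega)}\le C,
$$
where $C$ depends only on the quantities listed in the theorem.

Since $A_\delta\to A$ uniformly on bounded sets, testing the equations for $u_\delta$ and $u_{\delta'}$ with $u_\delta-u_{\delta'}$ shows that
$$
\int_\Omega\big(A(x,Du_\delta)-A(x,Du_{\delta'})\big)\cdot(Du_\delta-Du_{\delta'})\to0\qquad\mbox{as }\delta,\delta'\to0 .
$$
By \eqref{s1}, $u_\delta$ converges in $W^{1,m}(\Omega)$ to a Lipschitz solution $u$ of \eqref{dir}, with $|Du|\le C$. Remark 3.1 gives \eqref{est}. Uniqueness in $g+W^{1,q}_0(\Omega)$ follows from the strict monotonicity of $A$.

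Finally, let $A=\partial_zF$ and $v\in g+W^{1,1}_0(\Omega)$. As $A(\cdot,Du)$ is bounded, $v-u$ is an admissible test function, and by convexity
\begin{equation}\label{conv}
\int_\Omega F(x,Dv)-\int_\Omega F(x,Du)\ge\int_\Omega A(x,Du)\cdot D(v-u)=0 .
\end{equation}
By strict convexity, equality holds only if $v=u$.\qed

\subsection{Proof of Theorem \ref{loc}}

Let $B_{5R}\Subset\Omega$, $B=B_{4R}$, and let $\gamma$ be as in the previous proof. By \eqref{Fgr}, $u\in W^{1,p}(B_{5R})$. In particular $u$ is bounded in $B_{5R}$ also when $p>n$, and in that case $u\in C^\gamma_{\rm loc}(\Omega)$ by Lemma \ref{hold}(b). Hence in both cases the functions $g_\delta=u*\vartheta_\delta$ satisfy $|Dg_\delta|\le C\delta^{\gamma-1}$ in $B$, for small $\delta$.

We first show, by a variant of the usual mollification argument (see \cite{ELM}), that
\begin{equation}\label{nolav}
\limsup_{\delta\to0}\int_BF(x,Dg_\delta)\le\int_BF(x,Du).
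\end{equation}
Let $x\in B$, $\xi=Dg_\delta(x)$ and $|y-x|\le\delta$. By $(H2)$ and $F(\cdot,0)=0$ we have $|F(x,\xi)-F(y,\xi)|\le\Lambda\delta^\alpha(1+|\xi|)^q$. Using convexity and $(H2)$ again,
\begin{align*}
F(y,Du(y))&\ge F(y,\xi)+A(y,\xi)\cdot(Du(y)-\xi)\\
&\ge F(x,\xi)+A(x,\xi)\cdot(Du(y)-\xi)\\
&\qquad-C\delta^\alpha(1+|\xi|)^{q-1}\big(1+|\xi|+|Du(y)|\big).
\end{align*}
We integrate against $\vartheta_\delta(x-y)\,dy$, and the linear term drops out. Since $|\xi|\le(|Du|*\vartheta_\delta)(x)$ and $1+|\xi|\le C\delta^{\gamma-1}$, we obtain in $B$
$$
F(\cdot,Dg_\delta)\le F(\cdot,Du)*\vartheta_\delta+C\delta^{\alpha-(q-p)(1-\gamma)}\big(1+|Du|*\vartheta_\delta\big)^p .
$$
The exponent of $\delta$ is positive by \eqref{gam}, so \eqref{nolav} follows.

Let $u_\delta\in C^1(\overline B)$ be the minimizer with boundary values $g_\delta$, given by Theorem \ref{glob}. By \eqref{linf},
$$
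\|u_\delta\|_{L^\infty(B)}\le\|u\|_{L^\infty(B_{5R})}+C .
$$
If $p>n$, Lemma \ref{hold}(b) bounds $u_\delta$ in $C^\gamma(B_{2R})$ independently of $\delta$. The interior case of Proposition \ref{grad} now gives $|Du_\delta|\le C$ in $B_R$, with $C$ depending only on the quantities listed in the theorem.

By minimality, \eqref{nolav} and \eqref{Fgr}, $u_\delta$ is bounded in $W^{1,p}(B)$. Along a sequence $\delta\to0$ it converges weakly to some $\bar u\in u+W^{1,p}_0(B)$. By lower semicontinuity and \eqref{nolav}, $\int_BF(x,D\bar u)\le\int_BF(x,Du)$. Since $u$ is a local minimizer and $F$ is strictly convex, $\bar u=u$. Therefore $|Du|\le C$ in $B_R$.

Being locally Lipschitz, $u$ solves the Euler--Lagrange equation $\dv\,A(x,Du)=0$. By Remark 3.1 its gradient is locally H\"older continuous.\qed

\begin{thebibliography}{99}\small

\bibitem{BDS} A.Kh. Balci, L. Diening, M. Surnachev, New examples on Lavrentiev gap using fractals, Calc. Var. PDE 59 (2020), no. 180.

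\bibitem{Ba} P. Baroni, Sharp H\"older estimates for $p$-Laplace type equations with measure data, arXiv:2612.06270.

\bibitem{BCM} P. Baroni, M. Colombo, G. Mingione, Regularity for general functionals with double phase, Calc. Var. PDE 57 (2018), no. 62.

\bibitem{BG} L. Boccardo, T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{BDMS} V. B\"ogelein, F. Duzaar, P. Marcellini, C. Scheven, Boundary regularity for elliptic systems with $p,q$-growth, J. Math. Pures Appl. 159 (2022), 250--293.

\bibitem{BLS} L. Brasco, E. Lindgren, A. Schikorra, Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case, Adv. Math. 338 (2018), 782--846.

\bibitem{BGS} M. Bul\'\i\v cek, P. Gwiazda, J. Skrzeczkowski, On a range of exponents for absence of Lavrentiev phenomenon for double phase functionals, Arch. Ration. Mech. Anal. 246 (2022), 209--240.

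\bibitem{CM} M. Colombo, G. Mingione, Bounded minimisers of double phase variational integrals, Arch. Ration. Mech. Anal. 218 (2015), 219--273.

\bibitem{DM1} C. De Filippis, G. Mingione, Nonuniformly elliptic Schauder theory, Invent. Math. 234 (2023), 1109--1196.

\bibitem{DM2} C. De Filippis, G. Mingione, The sharp growth rate in nonuniformly elliptic Schauder theory, Duke Math. J. 174 (2025), 1775--1848.

\bibitem{DP} C. De Filippis, M. Piccinini, Borderline global regularity for nonuniformly elliptic systems, Int. Math. Res. Not. (2023), 17324--17376.

\bibitem{ELM} L. Esposito, F. Leonetti, G. Mingione, Sharp regularity for functionals with $(p,q)$ growth, J. Differential Equations 204 (2004), 5--55.

\bibitem{FG} R. Finn, D. Gilbarg, Asymptotic behavior and uniqueness of plane subsonic flows, Comm. Pure Appl. Math. 10 (1957), 23--63.

\bibitem{GG} M. Giaquinta, E. Giusti, Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form, J. Reine Angew. Math. 351 (1984), 55--65.

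\bibitem{HaS} P. Hartman, G. Stampacchia, On some non-linear elliptic differential-functional equations, Acta Math. 115 (1966), 271--310.

\bibitem{HO} P. H\"ast\"o, J. Ok, Maximal regularity for local minimizers of non-autonomous functionals, J. Eur. Math. Soc. 24 (2022), 1285--1334.

\bibitem{HS} J. Hirsch, M. Sch\"affner, Growth conditions and regularity, an optimal local boundedness result, Commun. Contemp. Math. 23 (2021), 2050029.

\bibitem{K} L. Koch, Global higher integrability for minimisers of convex functionals with $(p,q)$-growth, Calc. Var. PDE 60 (2021), no. 63.

\bibitem{L1} G.M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem{L2} G.M. Lieberman, The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations, Comm. PDE 16 (1991), 311--361.

\bibitem{M} P. Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions, J. Differential Equations 90 (1991), 1--30.

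\bibitem{RSS} F. Rend\'on, B. Sirakov, M. Soares, Boundary weak Harnack estimates and regularity for elliptic PDE in divergence form, arXiv preprint, July 2022.

\bibitem{Sa} M.V. Safonov, Boundary estimates for positive solutions to second order elliptic equations, arXiv:0810.0522.

\bibitem{Se} J. Serrin, The problem of Dirichlet for quasilinear elliptic differential equations with many independent variables, Philos. Trans. Roy. Soc. London A 264 (1969), 413--496.

\bibitem{St} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier 15 (1965), 189--257.

\bibitem{Str} M. Strunk, Boundary regularity for parabolic systems with nonstandard $(p,q)$-growth conditions in smooth convex domains, arXiv:2601.16546.

\end{thebibliography}

\end{document}
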